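\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=2.5cm,vmargin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title{A power saving in Newman's conjecture for the partition function}
\author{Claude}
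\date{Autonomous unpublished manuscript}

\begin{abstract}
Newman's Conjecture predicts that the partition function $p(n)$ visits every residue class modulo $M$ infinitely often. It is now known for all $M$ prime to $6$, but for a nonzero class the known lower bounds for the number of visits up to $X$ are smaller than $\sqrt X$. We prove the lower bound $X^{3/4-\epsilon}$ when $M$ is a power of a prime $\ell\ge5$, and more generally when $M$ is prime to $6$ and the class has prime power order in $\ZZ/M\ZZ$. For the remaining classes we gain a power of $\log X$. The bound $X^{3/4-\epsilon}$ comes from a general theorem on the coefficients of cusp forms of half-integral weight modulo odd prime powers.
\end{abstract}
\maketitle

\section{Introduction}

Let $p(n)$ be the number of ways to write $n$ as a sum of positive integers without regard to order, with $p(0)=1$. Ramanujan's congruences show that $p(n)$ is divisible by each of $5$, $7$ and $11$ along an arithmetic progression. Ono \cite{ON} found such progressions for every prime $\ell\ge5$, and Ahlgren \cite{AH} found them for every modulus prime to $6$. Thus, if we put
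\[
\mathcal N(r,M;X):=\#\{n\le X: p(n)\equiv r \pmod M\},
\]
then $\mathcal N(0,M;X)\gg_M X$ whenever $(M,6)=1$. The other residue classes are the subject of a conjecture of Newman \cite{NE}.

\begin{conj}[Newman's Conjecture]
For all integers $M\ge1$ and $r$, we have $\mathcal N(r,M;X)\to\infty$ as $X\to\infty$.
\end{conj}

Several small moduli were settled by Kolberg \cite{KO}, Newman \cite{NE}, Atkin \cite{AT} and Kl\o ve \cite{KL}. Building on work of Ono \cite{ON} and of Bruinier and Ono \cite{BO}, Ahlgren and Boylan \cite{AB1,AB2} proved that
\begin{equation}\label{e:old}
\mathcal N(r,M;X)\gg_M \frac{\sqrt X}{\log X}
\end{equation}
when $M$ is a power of a prime $\ell\ge5$. For these moduli, Chen \cite{CHE} improved \eqref{e:old} by an arbitrary power of $\log\log X$. Choi and Lee \cite{CL} obtained \eqref{e:old} for almost all $M$ with a given number of prime divisors, and Choi \cite{CHO} has recently obtained it for all $M$ prime to $6$.

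All of these bounds come from multiplying a single index $24n-1$ by squares, and that method cannot give more than a constant times $\sqrt X$. The same barrier appears in the easier problem of counting coefficients that are not divisible by an odd prime. There the best general bound we know of is $\sqrt X/\log\log X$, due to Bella\"iche, Green and Soundararajan \cite{BGS}. For the modulus $2$, Wang \cite{WA} has recently reached the exponent $3/4$ using identities special to characteristic $2$; see also \cite{MP} for further work on parity.

Our main theorem improves \eqref{e:old} for every $M$ prime to $6$, and passes the square-root barrier for every class of prime power order.

\begin{thm}\label{t:main}
Let $M$ be a positive integer prime to $6$, and let $r\not\equiv0\pmod M$.
\begin{enumerate}
\item If $M/(M,r)$ is a prime power, then for every $\epsilon>0$,
\[
\mathcal N(r,M;X)\gg_{M,\epsilon}X^{3/4-\epsilon}.
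\]
In particular, this holds for all $r$ when $M$ is a power of a prime $\ell\ge5$.
\item In all cases, there is $\delta=\delta(M)>0$ such that
\[
\mathcal N(r,M;X)\gg_M \frac{\sqrt X}{(\log X)^{1-\delta}}.
\]
\end{enumerate}
\end{thm}

Part (2) is a short deduction from the construction in \cite{CHO}. Part (1) is the main contribution of this paper, and it rests on the following result.

\begin{thm}\label{t:cusp}
Let $4\mid N$, and let $f=\sum_{n\ge1}a(n)q^n\in\ZZ[[q]]$ be a cusp form of weight $k+\frac12$ on $\Gamma_0(N)$ with real nebentypus. Let $\ell$ be an odd prime. Assume that $\ell\nmid a(n_0)$ for some $n_0$ whose square-free part does not divide $N\ell$. Then for all integers $j\ge1$ and $r$, and every $\epsilon>0$,
\[
\#\{n\le X: a(n)\equiv r\pmod{\ell^j}\}\gg_{f,\ell,j,\epsilon}X^{3/4-\epsilon}.
\]
\end{thm}

The hypothesis holds whenever $f$ modulo $\ell$ is supported on infinitely many square classes, which is the setting of \cite{BO,AB2,CHE}. So a cusp form has either $O(\sqrt X)$ or at least $X^{3/4-o(1)}$ coefficients up to $X$ that are prime to $\ell$.

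\begin{rmk}
One expects $\mathcal N(r,M;X)\gg_M X$ for all $r$ and $M$, and Theorem \ref{t:main} falls short of this in three ways. It says nothing about moduli divisible by $2$ or $3$. The exponent is $3/4$ rather than $1$. Finally, when $M/(M,r)$ has at least two prime divisors the gain is only logarithmic, because our method does not produce coefficients that are nonzero modulo two primes at once.
\end{rmk}

Here is the idea of the proof of Theorem \ref{t:cusp}. Let $d=d_1d_2$ be square-free, with $d_1$ and $d_2$ of similar size. We regard each $n\le X/d$ with $\ell\nmid a(dn)$ as an edge joining $n \bmod d_1$ to $n\bmod d_2$. Suppose that this graph has a matching of size about $\sqrt d$. If it has about $X/d^{3/2}$ edges or more, we stop. Otherwise, restricting $n$ to a class modulo a suitable prime $R$, smaller than $X/d^2$, isolates a large matching. This shows that a certain matrix of modular forms has large rank modulo $\ell$. Sturm's bound, applied to its minors, then gives a large matching for $dQQ'$, where $Q$ and $Q'$ are two new primes. We start from $d=1$, and we must stop by the time $d$ reaches $\sqrt X$. Summing over the possible $d$ gives about $X/\sqrt d\ge X^{3/4}$ coefficients.

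The use of Sturm's bound to find nonzero coefficients at multiples of a given prime goes back to Ono and Skinner \cite{OS} and Kohnen and Ono \cite{KON}. Sorting indices by a divisor near $\sqrt X$ also occurs in \cite{WA}, and products of sections of a modular form are used to bound their first exponents in \cite{MP}. We use the $q$-expansion principle as Radu does in \cite{RA}.

\subsection{A further application of Theorem \ref{t:cusp}}
Let $c_t(n)$ be the number of $t$-core partitions of $n$. For even $t$, Choi and Lee \cite{CL} proved the analogue of \eqref{e:old} for $c_t(n)$. For prime power moduli we obtain the following.

\begin{thm}\label{t:core}
Let $t>2$ be even, and let $\ell$ be a prime not dividing $6t(t^2-1)(t^2+23)$. If $j\geq 1$ and $r\not\equiv0\pmod{\ell^j}$, then for every $\epsilon>0$,
\[
\#\{n\le X: c_t(n)\equiv r \pmod{\ell^j}\}\gg_{t,\ell,j,\epsilon}X^{3/4-\epsilon}.
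\]
\end{thm}

\subsection{Organization of this paper}
Section \ref{s:pre} collects facts on Hecke operators, character sums and reduction modulo $\ell$. It also reduces the count in a residue class to a count of nonzero coefficients. Section \ref{s:cusp} contains the proof of Theorem \ref{t:cusp}. Theorems \ref{t:main} and \ref{t:core} are deduced in Section \ref{s:part}.

\section{Preliminaries}\label{s:pre}

We write $q=e^{2\pi iz}$ and $\zeta_m=e^{2\pi i/m}$. All lower bounds are meant for sufficiently large $X$. The $n$-th Fourier coefficient of $f$ is $a_f(n)$, and $a_f(x)=0$ if $x\notin\ZZ$. We call $f$ \emph{admissible of level $N$} if $f\in S_{k+\frac12}(\Gamma_0(N),\chi)\cap\ZZ[[q]]$ with $k\ge2$ and $\chi$ real. For a prime $P\nmid N$, the $n$-th coefficient of $f|T_{P^2}$ is
\begin{equation}\label{e:hecke}
a_f(P^2n)+\chi(P)\leg{(-1)^kn}{P}P^{k-1}a_f(n)+P^{2k-1}a_f(n/P^2).
\end{equation}

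The first lemma is an argument of Serre \cite[\S6.4]{SE}, in the form used in \cite{BO} and \cite{CL}.

\begin{lem}\label{l:serre}
Let $f$ be admissible of level $N$, and let $M\ge1$. There is a finite Galois extension $L/\Q$, unramified at the primes not dividing $NM$, such that every prime $P$ that splits completely in $L$ satisfies $P\equiv1\pmod{NM}$ and $f|T_{P^2}\equiv2f\pmod M$. For such $P$, all $n$ and all $e\ge0$, we have modulo $M$
\begin{gather}
a_f(P^2n)\equiv\Big(2-\leg nP\Big)a_f(n)-a_f(n/P^2),\label{e:rec}\\
a_f(nP^{2e})\equiv\begin{cases}a_f(n)&\text{if }\leg nP=1,\\ (2e+1)a_f(n)&\text{if }\leg nP=-1.\end{cases}\label{e:pow}
\end{gather}
\end{lem}

\begin{proof}
For every square-free $t$, the Shimura lift $\mathrm{Sh}_t(f)$ lies in $\Lambda:=S_{2k}(\Gamma_0(N))\cap\ZZ[[q]]$ by \cite{SH,NI}. Take a basis $G_i$ of $S_{2k}(\Gamma_0(N))$ consisting of eigenforms of the $T_P$ with $P\nmid N$, with coefficients in the ring of integers $\mathfrak o$ of a number field. Choose $c\ge1$ with $c\Lambda\subset\sum_i\mathfrak oG_i$, and let $c'$ be the largest divisor of $c$ composed of primes dividing $M$.

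Let $L$ be generated by $\zeta_{NM}$ and by the fields cut out by the reductions modulo $c'M$ of the Galois representations attached to the $G_i$ in \cite{DE}. If $P$ splits completely in $L$, then the eigenvalue of $T_P$ on each $G_i$ is $2$ modulo $c'M$. Hence $\Lambda|(T_P-2)\subset M\ZZ[[q]]$. So every Shimura lift of $f|T_{P^2}-2f$ vanishes modulo $M$, and by M\"obius inversion so does the form itself. Now \eqref{e:rec} follows from \eqref{e:hecke}, and \eqref{e:pow} follows from \eqref{e:rec} by induction on $e$.
\end{proof}

\begin{lem}\label{l:period}
Let $f$ be admissible of level $N$, and let $P\nmid NM$ be a prime. There is $e\ge1$ such that $a_f(nP^{2e})\equiv a_f(n)\pmod M$ for all $n$.
\end{lem}

\begin{proof}
Let $\Lambda'$ be the lattice of forms with integral coefficients in the space containing $f$. For $n$ with $P^2\nmid n$, define $b_i\in\mathrm{Hom}(\Lambda',\ZZ/M\ZZ)$ by $b_i(g)=a_g(nP^{2i})$. By \eqref{e:hecke},
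\[
b_{i+1}(g)=b_i(g|T_{P^2})-P^{2k-1}b_{i-1}(g)\qquad(i\ge1).
\]
So $(b_{i-1},b_i)\mapsto(b_i,b_{i+1})$ is given by a permutation of the finite set $\mathrm{Hom}(\Lambda',\ZZ/M\ZZ)^2$ that depends on neither $n$ nor $i$. Take $e$ to be its order.
\end{proof}

Let $\cP$ be a set of primes in $(Z,2Z]$ with $\#\cP\gg Z/\log Z$. For a Dirichlet character $\psi$, put $\mu(\psi):=\frac1{\#\cP}\sum_{P\in\cP}\psi(P)$. We call a positive integer $n$ \emph{unbiased} if $\leg nP$ takes each of the values $1$ and $-1$ for at least a quarter of the $P\in\cP$, and \emph{biased} otherwise.

\begin{lem}\label{l:sieve}
Fix an integer $s\ge1$, and let $Z$ be large.
\begin{enumerate}
\item For $0<\eta\le1$, there are $O(\eta^{-4s}(\log Z)^{2s})$ primitive characters $\psi$ of conductor at most $(2Z)^s$ with $|\mu(\psi)|\ge\eta$.
\item The biased integers $n\le Z^s$ have $O((\log Z)^{2s+2})$ different square-free parts.
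\end{enumerate}
\end{lem}

\begin{proof}
Write $\big(\sum_{P\in\cP}\psi(P)\big)^{2s}=\sum_{m\le(2Z)^{2s}}b_m\psi(m)$, so that $\sum b_m^2\le(2s)!\,(\#\cP)^{2s}$. By the large sieve inequality \cite[Theorem 7.13]{IK}, the number $B$ of characters in (1) satisfies $B(\eta\,\#\cP)^{4s}\ll Z^{2s}(\#\cP)^{2s}$. This proves (1).

Let $n\le Z^s$, and let $\psi$ be the primitive character attached to $\Q(\sqrt n)$. Its conductor is at most $4Z^s$, and $\psi(P)=\leg nP=\pm1$ for all but at most $s$ primes of $\cP$. If $n$ is biased, then $|\mu(\psi)|\ge1/3$. So (2) follows from (1).
\end{proof}

Let $N\mid N'$ and $\ell\nmid N'/N$. Let $\cO$ be the localization of $\ZZ[\zeta_{N'}]$ at a prime $\lambda$ above $\ell$. For $g\in\cO[[q^{1/N'}]]$, let $\ord g$ be the least exponent of $q$ whose coefficient is nonzero modulo $\lambda$, or $\infty$ if there is none.

\begin{lem}\label{l:sturm}
Let $g$ be a modular form of integral weight $w$ on $\Gamma(N')$ with coefficients in $\cO$, and assume that $g\not\equiv0\pmod\lambda$.
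\begin{enumerate}
\item For $\gamma\in\Gamma_1(N)$, the form $g|_w\gamma$ has coefficients in $\cO$ and is nonzero modulo $\lambda$.
\item If $\Gamma'$ is a group with $\Gamma(N')\subset\Gamma'\subset\Gamma_1(N)$, then $\ord(g|_w\gamma)\le\frac w{12}[\SL_2(\ZZ):\Gamma']$ for some $\gamma\in\Gamma'$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is the $q$-expansion principle \cite[VII, Corollaire 3.12]{DR} (see also \cite{RA}), which gives this conclusion for all $\gamma\in\Gamma_0(\ell^m)$, where $\ell^m\,\|\,N'$. By (1), the product of the $g|_w\gamma$ over $\gamma\in\Gamma(N')\backslash\Gamma'$ is a modular form on $\Gamma'$ that is nonzero modulo $\lambda$. By Sturm's theorem \cite{ST}, its order is at most $\frac1{12}[\SL_2(\ZZ):\Gamma']$ times its weight. This gives (2).
\end{proof}

The last lemma passes from nonzero coefficients to residue classes, following \cite{BO}.

\begin{lem}\label{l:classes}
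Let $M$ be odd, let $r\in\ZZ$, and let $a(n)$ be a sequence of integers. Let $\cS$ be a set of positive integers that is stable under multiplication by squares prime to $M$. Assume that for every prime power $\ell^v\,\|\,M$ there is an admissible $f_\ell$ with $a(n)\equiv a_{f_\ell}(n)\pmod{\ell^v}$ for all $n\in\cS$.
\begin{enumerate}
\item Assume that $M/(M,r)$ is a power of a prime $\ell\mid M$, and that for some $\theta>1/2$ there are $\gg X^\theta$ integers $n\le X$ in $\cS$ with $\ell\nmid a(n)$. Then $\#\{n\le X:a(n)\equiv r\pmod M\}\gg_\epsilon X^{\theta-\epsilon}$.
\item Assume that $a(n_1)\equiv r\pmod M$ for some $n_1\in\cS$. Then there is $\delta>0$ such that $\#\{n\le X:a(n)\equiv r\pmod M\}\gg\sqrt X/(\log X)^{1-\delta}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $L$ be the compositum of the fields given by Lemma \ref{l:serre} for the pairs $(f_\ell,\ell^v)$. If $P$ splits completely in $L$, then \eqref{e:pow} holds modulo $M$ for the sequence $a(n)$ and all $n\in\cS$.

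(1) Let $s$ be a large integer, put $Z=X^{1/s}$, and let $\cP$ be the set of primes in $(Z,2Z]$ that split completely in $L$. By Lemma \ref{l:sieve}, at most $X^{1/2+o(1)}$ integers up to $X$ are biased. So there are $\gg X^{\theta(1-2M/s)}$ unbiased $n\in\cS$ with $n\le X(2Z)^{-2M}$ and $\ell\nmid a(n)$. Some $P\in\cP$ satisfies $\leg nP=-1$ for at least a quarter of them. For each of these $n$, choose $0\le e<M$ with
\[
(2e+1)a(n)\equiv r\pmod{\ell^v},\qquad 2e+1\equiv0\pmod{M/\ell^v}.
\]
Since $M/\ell^v$ divides $r$, we get $a(nP^{2e})\equiv r\pmod M$. The integers $nP^{2e}$ are distinct and at most $X$.

(2) The primes $P\nmid n_1$ that split completely in $L(\sqrt{n_1})$ have a density $\delta>0$. If $m$ is composed of such primes, then $a(n_1m^2)\equiv r\pmod M$ by \eqref{e:pow}. The number of these $m$ up to $Y$ is $\gg Y/(\log Y)^{1-\delta}$ by \cite[\S2]{SE}.
\end{proof}

\section{Proof of Theorem \ref{t:cusp}}\label{s:cusp}

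After multiplying $f$ by an integral form of level one and positive weight that is congruent to $1$ modulo $\ell^j$, we may assume that $f$ is admissible. We also replace $N$ by $N\ell$. Then $\ell\mid N$, and the square-free part of $n_0$ does not divide $N$. By Lemma \ref{l:classes}(1), it suffices to prove that
\begin{equation}\label{e:goal}
\#\{n\le X:\ell\nmid a(n)\}\gg_\epsilon X^{3/4-\epsilon}.
\end{equation}
Let $L$ be the field of Lemma \ref{l:serre} for $f$ and $M=\ell$. In this section, a \emph{split prime} is a prime that splits completely in $L$. Implied constants may depend on $f$, $N$ and $\ell$.

For $d\ge1$ and $Y>0$, put
\[
W(d,Y):=\{1\le n\le Y:(n,d)=1,\ \ell\nmid a(dn)\}.
\]
Let $d_1,d_2$ be coprime and let $W$ be a finite set of integers. We denote by $\tau(W;d_1,d_2)$ the least number of residue classes, each taken modulo $d_1$ or modulo $d_2$, that cover $W$. A \emph{matching} is a set of integers that are distinct modulo $d_1$ and distinct modulo $d_2$. By K\H{o}nig's theorem on bipartite graphs, $\tau(W;d_1,d_2)$ is the largest size of a matching contained in $W$.

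\subsection{A family of modular forms}
Put $\kappa=k+\frac12$ and $\Gamma=\Gamma_1(N)$. For $\alpha=\sm uvce\in\GL_2^+(\Q)$, let $(g|\alpha)(z):=(cz+e)^{-\kappa}g(\alpha z)$. Then $(g|\alpha)|\alpha'=\pm g|\alpha\alpha'$, with a sign that does not depend on $g$. For $\gamma=\sm uvce\in\Gamma$, let $g\|\gamma:=\leg ce g|\gamma$. This is the action of $\Gamma$ defined by the theta multiplier, and it fixes $f$. If $m\ge1$ divides $v$, then
\begin{equation}\label{e:conj}
\big(g(z/m)\big)\big\|\gamma=\leg me\,(g\|\gamma^*)(z/m),\qquad \gamma^*:=\sm u{v/m}{cm}e\in\Gamma .
\end{equation}

Let $\PP(m):=\PP^1(\ZZ/m\ZZ)$, on which matrices act from the right. We identify $b\in\ZZ/m\ZZ$ with $(1:b)$ and call these points \emph{finite}. We write $\infty=(0:1)$.

Let $D$ be a product of distinct split primes, and let $\Gamma^D$ be the subgroup of $\Gamma$ defined by $D^2\mid v$. By \eqref{e:conj}, the function $g_D(z):=D^{-2}f(z/D^2)$ is fixed by $\Gamma^D$. Taking the top row identifies $\Gamma^D\backslash\Gamma$ with $\PP(D^2)$. For $x\in\PP(D)$, define
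\[
\Phi_x=\Phi_x[D,f]:=\sum_\gamma g_D\|\gamma,
\]
where $\gamma$ runs over the cosets whose top row reduces to $x$. Then
\begin{equation}\label{e:equiv}
\Phi_x\|\gamma=\Phi_{x\gamma}\qquad(\gamma\in\Gamma).
\end{equation}
The cosets above a finite point $b$ are represented by the matrices $\sm1{b'}01$ with $b'\equiv b\pmod D$, so
\begin{equation}\label{e:finite}
\Phi_b=\frac1D\sum_{n\ge1}a(Dn)\zeta_D^{bn}q^{n/D}.
\end{equation}

Suppose that $D=D'Q$ with $Q$ prime, so that $\PP(D)=\PP(D')\times\PP(Q)$. For $x\in\PP(D')$ and $b\in\ZZ/D'\ZZ$, we have
\begin{align}
\sum_{s\in\PP(Q)}\Phi_{(x,s)}[D,f]&=\Phi_x[D',f|T_{Q^2}],\label{e:all}\\
\sum_{s\in\ZZ/Q\ZZ}\Phi_{(b,s)}[D,f]&=\frac1{D'}\sum_{n\ge1}a(Q^2D'n)\zeta_{D'}^{bn}q^{n/D'}.\label{e:fin}
\end{align}
Indeed, \eqref{e:fin} follows from \eqref{e:finite}. For \eqref{e:all}, recall that $f|T_{Q^2}$ is by definition the trace of $g_Q$ from $\Gamma^Q$ to $\Gamma$ \cite[\S1]{SH}. For $m=D'^2$, the map $\gamma\mapsto\gamma^*$ carries representatives of $\Gamma^D\backslash\Gamma^{D'}$ to representatives of $\Gamma^Q\backslash\Gamma$. By \eqref{e:conj}, the trace of $g_D$ from $\Gamma^D$ to $\Gamma^{D'}$ is therefore $D'^{-2}(f|T_{Q^2})(z/D'^2)$, and \eqref{e:all} follows.

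Next let $R\equiv1\pmod N$ be a prime not dividing $D$. The double coset $\mathcal A:=\Gamma\sm100R\Gamma$ is the union of the cosets $\Gamma\alpha_i$, where
\[
\alpha_i=\sm1{Di}0R\quad(0\le i<R),\qquad \alpha_R=\sm R001 .
\]
For $\alpha\in\mathcal A$, define a family $\Phi^\alpha=(\Phi^\alpha_x)_{x\in\PP(D)}$ by $\Phi^\alpha_x:=\Phi_{x\alpha^{-1}}|\alpha$. By \eqref{e:equiv}, for $\gamma\in\Gamma$ we have
\begin{equation}\label{e:perm}
\Phi^{\gamma\alpha}_x=\pm\Phi^\alpha_x,\qquad \Phi^\alpha_x\|\gamma=\pm\Phi^{\alpha\gamma}_{x\gamma},
\end{equation}
with signs that do not depend on $x$.

Put $N'=ND^2R$, and let $\cO$ and $\lambda$ be as in Lemma \ref{l:sturm}. Let $\cV$ be the $\cO$-span of the families $\Phi^\alpha$. It has the following properties.
\begin{itemize}
\item[(V1)] For $\Psi\in\cV$ and $\gamma\in\Gamma$, there is $\Psi'\in\cV$ with $\Psi_x\|\gamma=\Psi'_{x\gamma}$ for all $x$.
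\item[(V2)] Each $\Psi_x$ is a modular form of weight $\kappa$ on $\Gamma(N')$ with coefficients in $\cO$.
\item[(V3)] Let $R\bar R\equiv1\pmod D$. For finite $b$, we have $\Psi_b=\sum_{m\ge1}c(m)\zeta_D^{\bar Rbm}q^{m/(DR)}$, where $c(m)$ does not depend on $b$ and is an $\cO$-linear combination of $a(Dm)$ and $a(Dm/R^2)$.
\end{itemize}

Property (V1) follows from \eqref{e:perm}. Property (V3) follows from \eqref{e:finite}, since $b\alpha_i^{-1}=\bar Rb$ for $i<R$ and $b\alpha_R^{-1}=Rb$.

For (V2), note that $\Phi^{\alpha_0}_x$ is fixed by $\Gamma(N')$, by \eqref{e:conj} and \eqref{e:equiv}. Every $\Phi_x^\alpha$ is, up to sign, a $\Gamma$-translate of such a function, and $\Gamma(N')$ is normal in $\Gamma$. It remains to check the coefficients. For $\gamma\in\Gamma$, write $\sm100{D^2}\gamma=\gamma'\sm uv0e$ with $\gamma'\in\SL_2(\ZZ)$, $u,e>0$ and $ue=D^2$. Since $u\equiv e\equiv1\pmod N$, we have $\gamma'\in\Gamma$. Hence
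\[
g_D\|\gamma=\pm D^{2\kappa-2}e^{-\kappa}f\Big(\frac{uz+v}e\Big).
\]
The primes dividing $DR$ are $1$ modulo $4\ell$, so their square roots are units of $\cO$. This proves (V2).

\subsection{An upper bound for a rank}
From now on $D=d_1d_2QQ'$ is a product of distinct split primes, $Q$ and $Q'$ are primes, and $d=d_1d_2$. Put
\[
\sigma:=\sum_{i=1}^2\big(\#\PP(d_i)-\varphi(d_i)\big).
\]
For $\Psi\in\cV$ and functions $\beta:\PP(Q)\to\ZZ$ and $\beta':\PP(Q')\to\ZZ$, consider the matrix
\[
A(\Psi,\beta,\beta'):=\Big(\sum_{s,s'}\beta(s)\beta'(s')\Psi_{(x_1,x_2,s,s')}\Big)_{x_1\in\PP(d_1),\ x_2\in\PP(d_2)}.
\]
By its rank we always mean the rank of its reduction over the field $(\cO/\lambda)((q^{1/N'}))$.

\begin{lem}\label{l:rank}
Let $Y=\kappa N^2QQ'DR$ and $\tau=\tau(W(D,Y);d_1,d_2)$. If $\sum_s\beta(s)=\sum_{s'}\beta'(s')=0$, then for every $\Psi\in\cV$,
\[
\rk A(\Psi,\beta,\beta')\le16\tau+8\sigma .
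\]
\end{lem}

\begin{proof}
Write $A=A(\Psi,\beta,\beta')$. By (V1), for $\gamma\in\Gamma$,
\begin{equation}\label{e:move}
A\|\gamma=A(\Psi',\beta^\gamma,\beta'^\gamma)\quad\text{up to permutations of rows and columns},
\end{equation}
where $\Psi'\in\cV$ and $\beta^\gamma(s\gamma)=\beta(s)$. By (V2), the square of a $\rho\times\rho$ minor of $A$ is a modular form of integral weight $2\kappa\rho$ on $\Gamma(N')$. By Lemma \ref{l:sturm}(1), the matrices $A$ and $A\|\gamma$ have the same rank.

Assume first that $\beta(\infty)=\beta'(\infty)=0$. By (V3) and the Chinese Remainder Theorem, the entry of $A$ at finite points $b_1,b_2$ is
\[
\sum_{m\ge1}c'(m)\,\xi_1^{b_1m}\xi_2^{b_2m}q^{m/(DR)},\qquad
c'(m):=c(m)\sum_{s\ne\infty}\beta(s)\xi^{sm}\sum_{s'\ne\infty}\beta'(s')\xi'^{s'm},
\]
where $\xi_1,\xi_2,\xi,\xi'$ are roots of unity of orders $d_1,d_2,Q,Q'$. Since $\beta$ and $\beta'$ have sum zero, $c'(m)=0$ unless $(m,QQ')=1$. So every $m\le Y$ with $c'(m)\not\equiv0\pmod\lambda$ lies in $W(D,Y)\cup R^2W(D,Y)$ or has a common factor with $d$. These $m$ are covered by $2\tau+\sum_i(d_i-\varphi(d_i))$ classes modulo $d_1$ or $d_2$.

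Any set of terms with $m$ in a single such class contributes a matrix of rank at most one. So does each row or column indexed by a point that is not finite. Therefore
\[
A\equiv A_0+A_1\pmod\lambda,
\]
where $A_0$ has rank at most $\rho_0:=2\tau+\sigma$ and entries of order at least $0$, and the entries of $A_1$ have order greater than $Y/(DR)$.

Let $\rho>2\rho_0$. A $\rho\times\rho$ minor of $A_0+A_1$ is a signed sum of products of a minor of $A_0$ and the complementary minor of $A_1$. Hence every $\rho\times\rho$ minor of $A$ has order at least
\begin{equation}\label{e:order}
(\rho-\rho_0)\frac Y{DR}>\tfrac12\rho\kappa N^2QQ'.
\end{equation}
The group $\Gamma':=\Gamma\cap\Gamma_0(QQ')$ fixes $\infty$ in $\PP(Q)$ and in $\PP(Q')$. By \eqref{e:move}, the bound \eqref{e:order} thus holds for the minors of $A\|\gamma$ for every $\gamma\in\Gamma'$. But $[\SL_2(\ZZ):\Gamma']\le4N^2QQ'$. So Lemma \ref{l:sturm}(2), applied to the square of a minor, shows that all $\rho\times\rho$ minors of $A$ vanish modulo $\lambda$. Thus $\rk A\le2\rho_0$ in this case.

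Since $\Gamma$ is transitive on $\PP(Q)\times\PP(Q')$, it follows from \eqref{e:move} that $\rk A\le2\rho_0$ whenever each of $\beta$ and $\beta'$ vanishes at some point. In general, $\beta$ is the sum of $\beta(\infty)(\mathbf 1_\infty-\mathbf 1_0)$, which vanishes at $1$, and a function which vanishes at $\infty$. Both have sum zero, and the same applies to $\beta'$. So $A$ is a sum of four matrices of rank at most $2\rho_0$.
\end{proof}

\subsection{A lower bound for the rank}
The next lemma is purely combinatorial.

\begin{lem}\label{l:isolate}
Let $D\le X$, let $H$ be a nonempty set of integers in $[1,X]$, and put $\tau=\tau(H;d_1,d_2)$. There are a prime $R\equiv1\pmod N$ not dividing $D$, an integer $r_0$, and a matching $I\subset H\cap(r_0+R\ZZ)$ such that
\[
R\ll\frac{\#H}\tau(\log X)^3,\qquad \#I\gg\frac\tau{(\log X)^3},
\]
and the following holds. If $n\in H\cap(r_0+R\ZZ)$ is congruent modulo $d_1$ to an element of $I$, and modulo $d_2$ to an element of $I$, then $n\in I$.
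\end{lem}

\begin{proof}
In this proof a class is a residue class modulo $d_1$ or modulo $d_2$. Let $J$ be the least integer with $2^J>X$. For $\Delta=2^J,2^{J-1},\dots,1$ in turn, we do the following. At the start of the stage, each class contains at most $\Delta$ of the remaining elements of $H$. If fewer than $\tau/(J+1)$ classes contain more than $\Delta/2$ of them, we delete these classes with their elements and go on. Otherwise we stop.

If we never stopped, then $H$ would be covered by fewer than $\tau$ classes. So we stop at some $\Delta$, and the set $H'$ of remaining elements satisfies
\begin{equation}\label{e:reg}
\#H\ge\#H'\ge\frac{\Delta\tau}{4(J+1)} .
\end{equation}

There are at most $2\Delta\,\#H'$ ordered pairs $(n,n')$ of distinct elements of $H'$ in a common class. Each difference $n-n'$ has fewer than $J$ prime divisors. Among the first $4\Delta J$ primes that are $1$ modulo $N$ and do not divide $D$, there is therefore one, say $R$, that divides $n-n'$ for at most $\#H'/2$ of these pairs. By the prime number theorem for progressions, $R\ll\Delta(\log X)^2$.

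At least half of the $n\in H'$ share no class with another $n'\in H'$ satisfying $n'\equiv n\pmod R$. Choose $r_0$ so that $r_0+R\ZZ$ contains at least $\#H'/(2R)$ of these $n$, and let $I$ be the set of those it contains. Then $I$ is a matching, and the bounds for $R$ and $\#I$ follow from \eqref{e:reg}. Finally, let $n$ be as in the last sentence of the lemma. Neither of its classes was deleted, so $n\in H'$. The definition of $I$ then gives $n\in I$.
\end{proof}

We now combine the two lemmas to pass from multiples of $d$ to multiples of $D=dQQ'$.

\begin{lem}\label{l:step}
Let $D\le X$ and $W=W(d,X/d)$. Assume that $W$ contains a matching of $\nu\ge1$ elements $n$, all satisfying $\leg{dn}Q=\leg{dn}{Q'}=-1$. Then there is $Y>0$ such that
\[
Y\ll QQ'D\,\frac{\#W}\nu(\log X)^3\qquad\text{and}\qquad \tau(W(D,Y);d_1,d_2)+\sigma\gg\frac\nu{(\log X)^3}.
\]
\end{lem}

\begin{proof}
Put
\begin{gather*}
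h(n):=a(n)-a(Q^2n)-a(Q'^2n)+a(Q^2Q'^2n),\\
H:=\{1\le n\le X/d:(n,d)=1,\ \ell\nmid h(dn)\}.
\end{gather*}
By \eqref{e:rec}, $h(dn)$ is congruent modulo $\ell$ to an integral linear combination of the four numbers $a(dn/e^2)$ with $e\mid QQ'$. Hence $\#H\le4\,\#W$. If $\leg{dn}Q=\leg{dn}{Q'}=-1$, then \eqref{e:pow} gives $h(dn)\equiv4a(dn)\pmod\ell$. Hence $\tau(H;d_1,d_2)\ge\nu$.

Let $R$, $r_0$ and $I$ be given by Lemma \ref{l:isolate}, and put $Y=\kappa N^2QQ'DR$. Then $Y$ satisfies the stated bound. By Lemma \ref{l:rank}, it remains to find $\Psi\in\cV$, and $\beta,\beta'$ with sum zero, such that $\rk A(\Psi,\beta,\beta')\ge\#I$.

Let $\beta(\infty)=Q$ and $\beta(s)=-1$ for finite $s$, and define $\beta'$ in the same way. Modulo $\ell$, the function $\beta$ is the constant $1$ minus twice the indicator function of the finite points. We apply \eqref{e:finite}, \eqref{e:all} and \eqref{e:fin}, and use $f|T_{Q^2}\equiv f|T_{Q'^2}\equiv2f\pmod\ell$. For $b\in\ZZ/d\ZZ$, this gives
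\[
\sum_{s,s'}\beta(s)\beta'(s')\Phi_{(b,s,s')}\equiv\frac4d\sum_{n\ge1}h(dn)\zeta_d^{bn}q^{n/d}\pmod\lambda .
\]
Take
\[
\Psi:=R^{\kappa-1}\sum_{i=0}^{R-1}\zeta_R^{-QQ'r_0i}\,\Phi^{\alpha_i}\in\cV .
\]
The matrices $\alpha_i$ fix $\infty$, so they preserve $\beta$ and $\beta'$. The substitution $z\mapsto(z+Di)/R$ turns $q^{n/d}$ into $\zeta_R^{QQ'ni}q^{n/(dR)}$. Therefore the entry of $A(\Psi,\beta,\beta')$ at a finite point $b=(b_1,b_2)$ is congruent to
\[
\frac4d\sum_{n\equiv r_0\ (R)}h(dn)\zeta_d^{\bar Rbn}q^{n/(dR)} .
\]
Since $\ell\nmid 2d$, we may apply Fourier inversion in $b_1$ and in $b_2$. The submatrix on the finite points thus has the same rank as the $d_1\times d_2$ matrix $B$ with entries
\[
B_{c_1,c_2}:=\sum_{\substack{n\equiv c_1\ (d_1),\ n\equiv c_2\ (d_2)\\ n\equiv r_0\ (R)}}h(dn)q^{n/(dR)} .
\]
Consider the square submatrix $(B_{n,n'})_{n,n'\in I}$. Its diagonal entries have order at most $X/(d^2R)$. By the last property in Lemma \ref{l:isolate}, all its other entries have order greater than $X/(d^2R)$. So the diagonal term of its determinant has smaller order than every other term, and the determinant is nonzero modulo $\lambda$.
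\end{proof}

\subsection{Enlarging the matching}
Lemma \ref{l:step} gives a matching with respect to $(d_1,d_2)$. To continue, we need a larger one with respect to $(d_1Q,d_2Q')$. We obtain it by multiplying by squares.

Fix an integer $K\ge1$, on which implied constants may now depend. Put $Z=X^{1/(4K)}$, and let $\cP$ be the set of split primes $P\in(Z,2Z]$ with $\leg{n_0}P=-1$. The field $\Q(\sqrt{n_0})$ is ramified at a prime not dividing $N$, so it is not contained in $L$. As in \cite[Lemma 3.1]{CL}, the Chebotarev density theorem gives $\#\cP\gg Z/\log Z$.

We call a product $D$ of at most $2K$ primes of $\cP$ \emph{regular} if it is square-free and
\begin{itemize}
\item[(R1)] $|\mu(\psi)|\le2Z^{-1/8}$ for every nonprincipal character $\psi$ modulo a divisor of $D$;
\item[(R2)] $D$ is prime to the square-free part of every biased $n\le X$.
\end{itemize}
Divisors of regular numbers are regular.

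The product of $2K$ primes chosen independently and uniformly from $\cP$ is regular with probability $1-o(1)$. Indeed, repeated primes have probability $o(1)$, and by Lemma \ref{l:sieve}(2) condition (R2) excludes only $(\log Z)^{O(1)}$ primes. If (R1) fails, then for some $1\le s\le2K$ a product of $s$ of the chosen primes is the conductor of a primitive character with $|\mu(\psi)|\ge Z^{-1/8}$. By Lemma \ref{l:sieve}(1) there are $O(Z^{s/2}(\log Z)^{2s})$ such conductors, and this is $o((\#\cP)^s)$.

\begin{lem}\label{l:grow}
Let $D=d_1d_2QQ'$ be regular, and assume that $(2Z)^8DY\le X$. Then
\[
\tau(W(D,X/D);d_1Q,d_2Q')\gg Z\cdot\tau(W(D,Y);d_1,d_2).
\]
\end{lem}

\begin{proof}
Let $I\subset W(D,Y)$ be a matching for $(d_1,d_2)$ of the largest size $\nu$. We may assume that $\nu\ge1$. Choose $n\in I$ and $P_1,\dots,P_4\in\cP$ independently and uniformly, and put $m=n(P_1P_2P_3P_4)^2$.

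The square-free part of $Dn$ is divisible by $D$, so $Dn$ is unbiased by (R2). With probability at least $4^{-4}$, we therefore have $\leg{Dn}{P_i}=1$ for all $i$. In that case $m\in W(D,X/D)$ by \eqref{e:pow}.

Let $E$ be $d_1Q$ or $d_2Q'$. For $b\in(\ZZ/E\ZZ)^\times$, let $\pi_E(b)$ be the probability that $m\equiv b\pmod E$. By Parseval's identity,
\[
\sum_b\pi_E(b)^2=\frac1{\varphi(E)}\sum_{\psi\bmod E}\Big|\frac1\nu\sum_{n\in I}\psi(n)\Big|^2|\mu(\psi^2)|^8 .
\]
There are $O(1)$ characters with $\psi^2$ principal, and for the others $|\mu(\psi^2)|^8\le2^8/Z$ by (R1). The elements of $I$ are distinct modulo $E$, and $\nu\le\min(d_1,d_2)$. Hence
\[
\sum_b\pi_E(b)^2\ll\frac1{\varphi(E)}+\frac1{Z\nu}\ll\frac1{Z\nu}.
\]
If $T$ classes modulo $d_1Q$ or $d_2Q'$ cover $W(D,X/D)$, we may take them all to be reduced classes. The Cauchy--Schwarz inequality then gives $4^{-4}\ll(T/(Z\nu))^{1/2}$, so $T\gg Z\nu$.
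\end{proof}

\subsection{The iteration}

\begin{proof}[Proof of Theorem \ref{t:cusp}]
Choose $Q_1,Q_1',\dots,Q_K,Q_K'$ independently and uniformly from $\cP$. For $0\le t\le K$, put
\[
D_t:=Q_1Q_1'\cdots Q_tQ_t',\qquad W_t:=W(D_t,X/D_t).
\]
When $D_t$ is regular, put $\tau_t:=\tau(W_t;Q_1\cdots Q_t,Q_1'\cdots Q_t')$, and fix a matching $I_t\subset W_t$ of size $\tau_t$ that depends only on the first $2t$ primes. We have $\tau_0=1$, and we take $I_0=\{n_0\}$.

For $t<K$, we say that step $t$ is \emph{favorable} if $D_t$ is not regular, or if at least $\tau_t/32$ elements $n\in I_t$ satisfy
\begin{equation}\label{e:signs}
\leg{D_tn}{Q_{t+1}}=\leg{D_tn}{Q'_{t+1}}=-1 .
\end{equation}
Step $0$ is always favorable, by the definition of $\cP$. If $t\ge1$ and $D_t$ is regular, then $D_tn$ is unbiased for every $n\in I_t$, so each $n$ satisfies \eqref{e:signs} with probability at least $1/16$. It follows that, whatever the first $2t$ primes are, step $t$ is favorable with probability at least $1/32$. Hence, with probability at least $32^{-K}-o(1)$, the number $D_K$ is regular and all steps are favorable.

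We claim that in this event there is $0\le t\le K$ with
\begin{equation}\label{e:rich}
\#W_t\ge XZ^{-3t-15}.
\end{equation}
Suppose not. We show by induction that
\begin{equation}\label{e:ind}
\tau_t\gg Z^t(\log X)^{-3t}\qquad(0\le t\le K).
\end{equation}
This holds for $t=0$. Assume it for some $t<K$. Since step $t$ is favorable, Lemma \ref{l:step} applies with $d_1=Q_1\cdots Q_t$, $d_2=Q_1'\cdots Q_t'$, $D=D_{t+1}$ and $\nu\gg Z^t(\log X)^{-3t}$. We have $QQ'\ll Z^2$ and $D\ll Z^{2t+2}$. As \eqref{e:rich} fails, the number $Y$ given by the lemma satisfies
\[
(2Z)^8DY\ll Z^8\cdot Z^2\cdot Z^{4t+4}\cdot XZ^{-4t-15}(\log X)^{3t+3}=\frac XZ(\log X)^{3t+3}.
\]
So $(2Z)^8DY\le X$ for large $X$. Moreover $\sigma=0$ if $t=0$, and $\sigma\ll Z^{t-1}$ in general. Lemma \ref{l:step} therefore gives
\[
\tau(W(D,Y);d_1,d_2)\gg Z^t(\log X)^{-3t-3},
\]
and Lemma \ref{l:grow} gives \eqref{e:ind} for $t+1$. This proves \eqref{e:ind}. But then $\#W_K\ge\tau_K\ge Z^{K-15}=XZ^{-3K-15}$, contrary to our assumption. The claim follows.

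Consequently, there is one value of $t$ for which \eqref{e:rich} holds, with $D_t$ regular, with probability $\gg1$. So there are $\gg(Z/\log Z)^{2t}$ square-free products $d$ of primes of $\cP$ such that $\#W(d,X/d)\ge XZ^{-3t-15}$. Each $n\in W(d,X/d)$ gives an integer $dn\le X$ with $\ell\nmid a(dn)$. An integer up to $X$ has at most $4K$ prime divisors in $\cP$, so it arises from at most $2^{4K}$ values of $d$. Therefore
\[
\#\{n\le X:\ell\nmid a(n)\}\gg\frac{XZ^{-t-15}}{(\log Z)^{2t}}\gg XZ^{-K-16}=X^{3/4-4/K}.
\]
Since $K$ is arbitrary, this proves \eqref{e:goal}.
\end{proof}

\section{Proofs of Theorems \ref{t:main} and \ref{t:core}}\label{s:part}

Let $a(n):=p\big(\frac{n+1}{24}\big)$, which is understood to be $0$ unless $n\equiv-1\pmod{24}$. Thus $1/\eta(24z)=\sum_{n\ge-1}a(n)q^n$. We use three known results.

\begin{itemize}
\item[(A)] For every prime $\ell\ge5$ and every $v\ge1$, there is an admissible form $f_\ell$, whose level has no prime divisors other than $2$, $3$ and $\ell$, such that
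\[
f_\ell\equiv\sum_{\leg{-n}\ell\ne1}a(n)q^n\pmod{\ell^v}.
\]
The construction goes back to Ahlgren and Ono \cite{AH,AO}. This exact statement, with level $576$, is obtained by replacing $z$ by $24z$ in the proof of \cite[Proposition 2.1]{CHO}.
\item[(B)] (Kiming and Olsson \cite{KIO}.) If $\ell\ge5$ is prime, $0\le b<\ell$, and $p(\ell n+b)\equiv0\pmod\ell$ for all $n\ge0$, then $24b\equiv1\pmod\ell$.
\item[(C)] (Choi \cite[\S1.1 and \S5]{CHO}.) If $(M,6)=1$ and $r\in\ZZ$, then there is $m\ge1$ with $a(23m^2)\equiv r\pmod M$, and $m$ can be taken divisible by every prime divisor of $M$ that is not inert in $\Q(\sqrt{-23})$.
\end{itemize}
Statement (C) is needed only for part (2) of Theorem \ref{t:main}.

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $\cS$ be the set of $n\ge1$ with $\leg{-n}\ell\ne1$ for every prime $\ell\mid M$. By (A), the sequence $a(n)$ and the set $\cS$ satisfy the standing assumptions of Lemma \ref{l:classes}. Since $r\not\equiv0\pmod M$, every $n$ with $a(n)\equiv r\pmod M$ has the form $24n'-1$ with $p(n')\equiv r\pmod M$. So it is enough to count such $n$.

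(1) Let $M/(M,r)$ be a power of the prime $\ell$. Choose $0<b<\ell$ with $\leg{1-24b}\ell=-1$. By (B), there is a positive integer $n_0\equiv24b-1\pmod{24\ell}$ with $\ell\nmid a(n_0)$, and then $\ell\nmid a_{f_\ell}(n_0)$. The integer $n_0$ is prime to $6\ell$, and it is not a square because $n_0\equiv-1\pmod{24}$. So Theorem \ref{t:cusp} applies to $f_\ell$, and there are $\gg X^{3/4-\epsilon}$ integers $n\le X$ with $\ell\nmid a_{f_\ell}(n)$.

By Lemma \ref{l:period}, there is a fixed integer $m$, divisible by every prime divisor of $M$ other than $\ell$, such that $a_{f_\ell}(nm^2)\equiv a_{f_\ell}(n)\pmod\ell$ for all $n$. If $\ell\nmid a_{f_\ell}(n)$, then (A) shows that $nm^2\in\cS$ and $\ell\nmid a(nm^2)$. Thus there are $\gg X^{3/4-\epsilon}$ elements of $\cS$ up to $X$ at which $a$ is prime to $\ell$. Lemma \ref{l:classes}(1) completes the proof.

(2) The integer $23m^2$ given by (C) lies in $\cS$, so Lemma \ref{l:classes}(2) applies. We take the least of the resulting $\delta$ over the classes $r$.
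\end{proof}

\begin{proof}[Proof of Theorem \ref{t:core}]
The series
\[
\frac{\eta(24tz)^t}{\eta(24z)}=\sum_{n\ge0}c_t(n)q^{24n+t^2-1}
\]
is a modular form of weight $\frac{t-1}2$ on $\Gamma_0(576t)$ with real nebentypus. By \cite[\S3]{CL}, the sum of its terms with exponent prime to $\ell$ is congruent modulo $\ell^j$ to a cusp form $f\in\ZZ[[q]]$ of half-integral weight on $\Gamma_0(576t\ell^2)$ with the same nebentypus. Since $c_t(0)=c_t(1)=1$, the coefficients of $f$ at $t^2-1$ and $t^2+23$ are prime to $\ell$. By Theorem \ref{t:cusp}, it suffices to show that the square-free part of one of these two numbers does not divide $6t$.

Suppose that both square-free parts divide $6t$. Both numbers are $3$ modulo $4$. The first is prime to $2t$, so $t^2-1=3u^2$ for some $u$. Since $-3$ is not a square modulo $23$, we get $23\nmid t$. Then the second number is also prime to $2t$, so $t^2+23=3v^2$ for some $v$. Hence $v^2-u^2=8$, which forces $u^2=1$ and $t=2$. This contradicts $t>2$.
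\end{proof}

\end{document}
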